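\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\feq}{\overline{\mathbb F}_q}
\newcommand{\af}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\LL}{\mathcal L}
\newcommand{\JJ}{\mathcal J}
\newcommand{\OO}{\mathcal O}
\newcommand{\Berl}{\operatorname{Berl}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[M\"obius autocorrelations in characteristic 2]
{The exponent $3/4$ for autocorrelations of the M\"obius function of every order in characteristic 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a finite field of even order $q$, we show that the $r$-point autocorrelation of the M\"obius function on monic polynomials of degree $n$ is at most $(54r)^{(n+1)/2}q^{3(n+1)/4}$, for every $r$ and uniformly in the shifts.
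\end{abstract}
\maketitle

\section{Introduction}

Write $\mu$ for the M\"obius function of $\fq[x]$ and $M_n$ for the set of the $q^n$ monic polynomials of degree $n$. Given distinct $\alpha_1,\dots,\alpha_r\in\fq[x]$ of degree less than $n$, and exponents $\epsilon_i\in\{1,2\}$ of which at least one is odd, we study
\begin{equation}
C(\alpha_1,\dots,\alpha_r;n)=\sum_{F\in M_n}\mu(F+\alpha_1)^{\epsilon_1}\cdots\mu(F+\alpha_r)^{\epsilon_r}.
\end{equation}
Chowla's conjecture for $\fq[x]$ predicts that this sum is $o(q^n)$.

Carmon and Rudnick \cite{CR} saved a factor $q^{1/2}$ when $q$ is odd and large. Carmon \cite{Carmon} did the same for even $q$, proving for $n>2$ that
\begin{equation}\label{carmon}
|C(\alpha_1,\dots,\alpha_r;n)|\le rnq^{n-\frac12}+\tfrac34(r+3)n^2q^{n-1}.
\end{equation}
For $\mu(F)\mu(F+\alpha)$ with $\alpha$ constant, Gorodetsky and Sawin \cite{GS} saved a factor $q$. In odd characteristic $p$, Sawin and Shusterman \cite{SS1,SS2} proved the conjecture for fixed $q$, large in terms of $p$ and $r$, with a bound $q^{\vartheta n}$ in which $\vartheta$ tends to $1-\frac1{2p}$ as $q$ grows. They asked in \cite{SS1} for an extension to characteristic 2. Two-point correlations over all large odd fields, prime fields included, are treated by Gou, Wang and Xu \cite{GWX}.

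Our concern is the size of the exponent when $q$ is even, as we assume from now on. We show that the exponent $3/4$ is admissible however many shifts there are.

\begin{thm}\label{main}
Let $q$ be even and $r,n\ge2$. For all distinct $\alpha_1,\dots,\alpha_r\in\fq[x]$ of degree less than $n$, and all $\epsilon_i\in\{1,2\}$ of which at least one is odd,
\begin{equation}\label{main eq}
|C(\alpha_1,\dots,\alpha_r;n)|\le(54r)^{\lceil n/2\rceil}\,q^{\,n-\frac12(\lfloor n/2\rfloor-1)}\le(54r)^{\frac{n+1}2}q^{\frac34(n+1)}.
\end{equation}
\end{thm}

The power of $q$ in the first bound is smaller than in \eqref{carmon} for every $n\ge6$. The theorem also applies to a fixed field. It gives a power saving as $n\to\infty$ once $q>(54r)^2$, and the bound $q^{(3/4+\varepsilon)(n+1)}$ once $q^{2\varepsilon}\ge54r$.

When only one $\epsilon_i$ is odd, a sieve argument suffices; it is given in section \ref{sec:one}. In the remaining case the exponent $3/4$ persists in short intervals and against quadratic phases. Let $\chi_2(u)=(-1)^{\operatorname{Tr}_{\fq/\mathbb F_2}u}$.

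\begin{thm}\label{short}
In the setting of Theorem \ref{main}, suppose that at least two of the $\epsilon_i$ are odd. Let $F_0\in M_n$ and $1\le n_0\le n$, and let $\Theta(F)$ be a polynomial over $\fq$ of degree at most $2$ in the coefficients of $F$. Then
\[
\Bigg|\sum_{\deg(F-F_0)<n_0}\chi_2(\Theta(F))\prod_{i=1}^r\mu(F+\alpha_i)^{\epsilon_i}\Bigg|
\le\Big(\frac{108\,rn}{n_0}\Big)^{\frac{n_0}2+1}q^{\frac34n_0+1}.
\]
\end{thm}

Following Sawin and Shusterman, we split the sum into classes on which a derivative is fixed. Each class is an affine space of dimension about $n/2$. On it the summand turns out to be an additive character of a sum of terms $y^3/t$, with $y$ and $t$ affine-linear. This phase grows quadratically at infinity, whereas the general bound for short sums of trace functions in \cite{SS3} allows only linear growth. Our main tool, Theorem \ref{exp thm}, gives square-root cancellation for such phases when the number of terms is about twice the dimension or more. As in \cite{SS2}, the proof rests on Artin's vanishing theorem. The new point is the choice of the affine variety to which that theorem is applied. It is built from the product of all the denominators $t$, so that the local analysis is needed only extremely close to the poles, where the growth at infinity does not interfere.

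A random model suggests that the true exponent in \eqref{main eq} is $1/2$. We neither prove nor disprove this. We estimate the sum over the classes trivially, and going below $3/4$ along these lines would require cancellation between different classes.

\section{The M\"obius function as a sum of residues}

\subsection{Berlekamp's formula}
If $G\in\fq[x]$ is squarefree with roots $\rho_i\in\feq$, then
\begin{equation}\label{berl}
\mu(G)=(-1)^{\deg G}\chi_2(\Berl G),\qquad \Berl G=\sum_{i<j}\frac{\rho_i\rho_j}{(\rho_i+\rho_j)^2};
\end{equation}
see \cite{Berlekamp} and \cite[\S2]{Carmon}. We shall often use that $\chi_2(u^2)=\chi_2(u)$.

\subsection{Passing to the roots of the derivative}
Each $G\in\fq[x]$ determines polynomials $A,B,a,b,c,d$ by
\begin{equation}\label{decomp}
G=A^2+xB^2,\qquad A=a^2+xc^2,\qquad B=b^2+xd^2.
\end{equation}
Thus $G'=B^2$, $A'=c^2$ and $B'=d^2$. Put
\[
P=ac+xd^2,\qquad Q=c^2+bd.
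\]

\begin{prop}\label{formula}
Let $G$ be monic of odd degree. If $A$ vanishes at a root of $B$, then $\mu(G)=0$. Otherwise
\begin{equation}\label{res formula}
\mu(G)=\pm\chi_2\Big(\sum_{B(z)=0}\res_z\frac{PQ}{AB}\,dx\Big),
\end{equation}
with a sign depending only on $q$ and $\deg G$. In that case, for any Galois-stable set $Z$ of simple roots of $B$,
\begin{equation}\label{simple formula}
\chi_2\Big(\sum_{z\in Z}\res_z\frac{PQ}{AB}\,dx\Big)
=\chi_2\Big(\sum_{z\in Z}\frac{\big(A'(z)+z^{1/2}B'(z)\big)^3}{A(z)B'(z)^2}\Big).
\end{equation}
\end{prop}

The proof is a computation, which we postpone to section \ref{sec:comp}. Conrad, Conrad and Gross \cite{CCG} earlier expressed $\mu$ in characteristic 2 through residues and $2$-adic lifts. The quotient $Q/B$ also occurs in the work of Sugiyama and Yasuda \cite{SY} on tame covers.

\section{Reduction to an exponential sum}\label{sec:red}

\subsection{The exponential sum}
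Let $h\ge1$, and let $V\cong\af^h$ be the space of polynomials $S$ of degree less than $h$. Let $Z\subset Z^+\subset\feq$ be finite Galois-stable sets. Consider affine-linear functions on $V$ of the form
\[
t_z=S(z)+\tau_z\quad(z\in Z^+),\qquad y_z=S'(z)+\sigma_zS(z)+\eta_z\quad(z\in Z),
\]
and non-zero constants $\gamma_z$ for $z\in Z$. Here $\tau_z,\sigma_z,\eta_z,\gamma_z\in\feq$ depend Galois-equivariantly on $z$. Let $\Theta_0$ be a polynomial function on $V$ of degree at most $2$, defined over $\fq$. Set
\begin{equation}\label{phase}
U=\Big\{S\in V:\prod_{z\in Z^+}t_z\ne0\Big\},\qquad \varphi=\Theta_0+\sum_{z\in Z}\gamma_z\frac{y_z^3}{t_z}.
\end{equation}

\begin{thm}\label{exp thm}
If $\#Z\ge2h-1$, then for every real $\Lambda>0$,
\[
\Big|\sum_{S\in U(\fq)}\chi_2(\varphi(S))\Big|\le2(4\Lambda+4)^h\exp\Big(\frac{\#Z^+}{\Lambda}\Big)\,q^{\frac{h+1}2}.
\]
\end{thm}

This is proved in sections \ref{sec:van} and \ref{sec:betti}. The power of $q$ is within a factor $q^{1/2}$ of the best possible, since the mean square of the sum over the linear part of $\Theta_0$ is $\#U(\fq)$. In the rest of this section we deduce Theorem \ref{short} from it.

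\subsection{Splitting into classes}
Let $w(F)$ be the summand in Theorem \ref{short}, and let $I$ be the range of summation. Put
\[
m=\lceil n/2\rceil,\qquad \nu=2m+1-n\in\{1,2\},\qquad k=\Big\lfloor\frac{n_0+\nu}2\Big\rfloor,
\]
\[
h_0=n_0-k,\qquad \Lambda=rm/k,\qquad R=4\Lambda+4.
\]
Then $h_0\le k\le m$, so $\Lambda\ge r\ge2$ and $R\le6\Lambda$. We shall prove that
\begin{equation}\label{goal}
\Big|\sum_{F\in I}w(F)\Big|\le(54\Lambda)^k\,q^{\,n_0-\frac12(h_0-1)}.
\end{equation}
The trivial bound $q^{n_0}$ gives this if $h_0\le1$ or $q\le\Lambda^2$. So we assume $h_0\ge2$ and $q>\Lambda^2\ge r^2$.

The derivatives of the shifts may coincide, and we first separate them with an auxiliary factor. Take $N=x+\theta$ if $\nu=1$, and $N=x^2+x+\theta$ if $\nu=2$, where $\theta\in\fq$. Then $N'=1$, so $N$ is squarefree. For $\alpha\ne0$, the polynomial $(N\alpha)'=\alpha+N\alpha'$ vanishes for at most one $\theta$. Since $q>r^2$, we may fix $\theta$ so that the polynomials $\beta_i$ defined by $\beta_i^2=(N\alpha_i)'$ are distinct. They have degree less than $m$.

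For $F\in I$ define $B\in M_m$ by $B^2=(NF)'$. Then
\begin{equation}\label{AiBi}
N(F+\alpha_i)=A_i^2+xB_i^2,\qquad B_i=B+\beta_i\in M_m,
\end{equation}
for some polynomials $A_i$. The additive map $G\mapsto\sqrt{(NG)'}$ takes polynomials of degree less than $n_0$ to polynomials of degree less than $k$. Its kernel is $\{Ns^2:\deg s<h_0\}$, so it is onto. Hence $I$ is the union of $q^k$ \emph{classes}
\[
I_B=\{F\in I:(NF)'=B^2\},
\]
each a coset of that kernel. The index $B$ runs over the polynomials with $\deg(B-B_0)<k$, where $B_0^2=(NF_0)'$.

Call $z\in\feq$ \emph{special} for $B$ if it is a multiple root of $NB_1\cdots B_r$. For such $z$ put $\kappa_z=\max_i\ord_zB_i\ge1$, and define
\[
E=\prod_{z\text{ special}}(x-z)^{\lceil\kappa_z/2\rceil}\in\fq[x],\qquad e(B)=\deg E.
\]

\subsection{Bounding the sum over a class}

\begin{prop}\label{class prop}
If $e=e(B)$ satisfies $2e<h_0$, then
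\[
\Big|\sum_{F\in I_B}w(F)\Big|\le2R^{h_0-2e}\exp(k)\,q^{\frac{h_0+1}2+e}.
\]
\end{prop}

\begin{proof}
Put $h=h_0-2e$. Sorting $s$ by its residue modulo $E^2$ splits $I_B$ into $q^{2e}$ sets of the form $\{F_S=F+NE^4S^2:\deg S<h\}$. We show that the sum over such a set is either zero or, up to sign, a sum as in Theorem \ref{exp thm} with $\#Z^+\le rm=\Lambda k$. This gives the stated bound.

Let $A_i$ be attached to $F$ by \eqref{AiBi}. Put $N_i=\gcd(N,F+\alpha_i)$ and $L_i=N/N_i$. Since $N_i^2$ divides $A_i^2+xB_i^2$, the polynomial $N_i$ divides $A_i$ and $B_i$. Its roots are therefore special, so $N_i\mid E$, and $F_S+\alpha_i$ modulo $N_i^2$ does not depend on $S$. If $N_i$ has a common factor with $(F+\alpha_i)/N_i$, then every summand vanishes. Otherwise $\mu(F_S+\alpha_i)=\mu(N)\mu(G_{i,S})$, where
\[
G_{i,S}=\frac{N(F_S+\alpha_i)}{N_i^2}=(A_i^*+L_iE^2S)^2+x(B_i^*)^2,\qquad A_i^*=\frac{A_i}{N_i},\quad B_i^*=\frac{B_i}{N_i}.
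\]
This is monic of odd degree, so Proposition \ref{formula} applies to it.

Consider first a special root $z$ of $B_i^*$. The value of $A_i^*+L_iE^2S$ at $z$ does not depend on $S$. We may assume that it is non-zero, since otherwise every summand vanishes. Let $a,c,P,Q$ be attached to $G_{i,0}$, and write $L_iS=u^2+xv^2$. Passing from $G_{i,0}$ to $G_{i,S}$ replaces $(a,c)$ by $(a+Eu,c+Ev)$. Modulo $E^2$, this leaves $A_i^*$ and $Q$ unchanged and adds $E(av+cu)$ to $P$. As $\ord_zE^2\ge\ord_zB_i^*$, the residue at $z$ in \eqref{res formula} changes by
\[
\res_z\frac{E(av+cu)Q}{A_i^*B_i^*}\,dx,
\]
which is additive in $S$. So the special roots together contribute a constant sign times an additive character of $S$. This character is $\chi_2$ of an $\fq$-linear form.

Every other root $z$ of $B_i$ is a simple root of $B_i^*$. It is not a root of $NE$, nor of any $B_j$ with $j\ne i$. Writing $A=A_i^*+L_iE^2S$, we have
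\[
A(z)=(L_iE^2)(z)\,t_z,\qquad A'(z)+z^{1/2}(B_i^*)'(z)=(L_iE^2)(z)\,y_z,
\]
with $t_z$ and $y_z$ of the required form. Let $Z^+$ be the set of non-special roots of $B_1\cdots B_r$, and let $Z$ consist of those that belong to a $B_i$ with $\epsilon_i=1$. Then $w(F_S)\ne0$ exactly when $S\in U$. By \eqref{simple formula}, each $z\in Z$ contributes $\gamma_zy_z^3/t_z$ to the phase, with $\gamma_z=\big(L_iE^2/(B_i^*)'\big)(z)^2\ne0$.

Next, $\Theta(F_S)$ has degree at most $2$ in the squares of the coefficients of $S$. It is thus the square of a polynomial function of degree at most $2$, which may replace it inside $\chi_2$. Hence $w(F_S)=\pm\chi_2(\varphi(S))$ on $U(\fq)$, with a constant sign and with $\varphi$ as in \eqref{phase}.

Finally, each $B_i$ has at most $\sum\kappa_z\le2e$ special roots, counted with multiplicity. Two of the $\epsilon_i$ are odd, so $\#Z\ge2(m-2e)\ge2h$.
\end{proof}

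\subsection{Counting classes with many special points}
Put $l=\lceil k/2\rceil$.

\begin{lem}\label{count lem}
At most $rq^l$ of the $B$ have $B_i'=0$ for some $i$. For $0\le e\le l$, at most $R^{2e}\exp(k/16)\,q^{k-e}$ of the other $B$ have $e(B)\ge e$.
\end{lem}

\begin{proof}
Write $B=B_0+u^2+xv^2$ with $\deg u<l$ and $\deg v<k-l$. Then $B_i'=(B_0+\beta_i)'+v^2$ vanishes for at most one $v$, which proves the first claim.

Now fix $v$ with all $B_i'\ne0$. Let $\mathcal P$ be the set of pairs $(z,i)$ such that $z$ is a root of the non-zero polynomial
\[
NB_i'\prod_{j\ne i}(\beta_i+\beta_j).
\]
It does not depend on $u$, and $\#\mathcal P\le r(2+r(m-1))\le r^2m\le\Lambda^2k$. For each special $z$ choose $i(z)$ with $\ord_zB_{i(z)}=\kappa_z$. Then $(z,i(z))\in\mathcal P$.

If $e(B)\ge e$, choose integers $0\le e_z\le\lceil\kappa_z/2\rceil$ with sum $e$. Then
\begin{equation}\label{divis}
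(x-z)^{2e_z-1}\mid B_{i(z)}\qquad\text{whenever }e_z\ge1.
\end{equation}
These conditions are indexed by a multiset of $e$ elements of $\mathcal P$. If $u_1$ and $u_2$ satisfy \eqref{divis} for the same multiset, then $\prod(x-z)^{e_z}$ divides $u_1+u_2$. So a solution $u$ is determined by its coefficients of $x^e,\dots,x^{l-1}$, and there are at most $q^{l-e}$ solutions. The number of multisets is the coefficient of $X^e$ in $(1-X)^{-\#\mathcal P}$, which is at most
\[
R^{2e}(1-R^{-2})^{-\#\mathcal P}\le R^{2e}\exp\Big(\frac{\Lambda^2k}{R^2-1}\Big)\le R^{2e}\exp(k/16).
\]
Summing over the at most $q^{k-l}$ choices of $v$ finishes the proof.
\end{proof}

\subsection{Summing over the classes}
Put $e_0=\lceil h_0/2\rceil\le l$ and
\[
\mathcal M=R^k\exp(17k/16)\,q^{k+\frac{h_0+1}2}\le(18\Lambda)^kq^{\,n_0-\frac12(h_0-1)}.
\]
The classes with some $B_i'=0$ contribute at most $rq^{l+h_0}\le\mathcal M$. Among the others, those with a given value $e(B)<e_0$ contribute at most $2\mathcal M$, by Proposition \ref{class prop} and Lemma \ref{count lem}. Those with $e(B)\ge e_0$, estimated trivially, contribute at most
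\[
R^{2e_0}\exp(k/16)\,q^{k-e_0+h_0}\le3\mathcal M,
\]
where for odd $h_0$ we used $R\le3q$. The total is at most $(2e_0+4)\mathcal M$. Since $k\ge2$, we have $2e_0+4\le k+5\le3^k$, and \eqref{goal} follows.

We have $n_0/2\le k\le n_0/2+1$, and so $\Lambda\le2rn/n_0$ and $h_0\ge n_0/2-1$. Hence \eqref{goal} implies Theorem \ref{short}. For $n_0=n$ we have $k=m$, $\Lambda=r$ and $h_0=\lfloor n/2\rfloor$, and \eqref{goal} gives Theorem \ref{main} whenever two of the $\epsilon_i$ are odd.

\section{Vanishing of the cohomology}\label{sec:van}

We work over $\feq$, with $\overline{\mathbb Q}_\ell$-coefficients for an odd prime $\ell$. For a regular function $f$, let $\LL(f)$ be the rank one Artin--Schreier sheaf attached to the double cover $\theta^2+\theta=f$. It is self-dual, and $\LL(f+g)\cong\LL(f)\otimes\LL(g)$. Let $U$ and $\varphi$ be as in \eqref{phase}, and put $\LL=\LL(\varphi)$. Multiplying $y_z$ by a cube root of $\gamma_z$, we may drop the $\gamma_z$ in this section.

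\begin{prop}\label{van prop}
If $\#Z\ge2h-1$, then $H^i_c(U,\LL)=0$ for $i\notin\{h,h+1\}$.
\end{prop}

We use Artin's theorem \cite[XIV]{SGA4} in the following form. If $g$ is an affine morphism from a variety of dimension $h$, then $R^ig_*$ vanishes on constructible sheaves for $i>h$. As $U$ is smooth and affine, this and Poincar\'e duality settle the degrees $i<h$.

\subsection{Two local models}
Below, $j$ always denotes the relevant open immersion.

\begin{lem}\label{models}
Let $W$ be a variety, $W^\circ\subset W$ an open subset, and $\varphi_0$ a regular function on $W^\circ$.
\begin{enumerate}
\item Let $\omega$ be regular on $W$ and invertible on $W^\circ$. For $j:\Gm\times W^\circ\to\af^1_u\times W$, the complex $Rj_*\LL\big(\frac1{\omega u}+\varphi_0\big)$ vanishes along $u=0$.
\item For $j:\af^1\times\Gm\times W^\circ\to\af^2_{y,t}\times W$, the complex $Rj_*\LL\big(\frac{y^3}t+\varphi_0\big)$ vanishes along $t=0$.
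\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $s=1/u$, and let $K$ be the derived direct image of $\LL(s/\omega+\varphi_0)$ from $\af^1_s\times W^\circ$ to $\PP^1\times W$. The additive group $\af^1_v$ acts on $\PP^1\times W$ by $s\mapsto s+v\omega$, and this adds $v$ to the phase. By smooth base change, the pullback of $K$ under the action map is $\LL(v)\boxtimes K$. A point $\xi$ with $s=\infty$ is fixed by the action. Restricting to $\af^1_v\times\{\xi\}$, we find that the constant sheaf with stalk $\mathcal H^i(K)_\xi$ is isomorphic to its twist by $\LL(v)$. Hence $K_\xi=0$.

(2) By the K\"unneth formula for direct images over a field, we may take $W$ to be a point. Where $y\ne0$, part (1) applies with $\omega=y^{-3}$. It remains to treat the origin. The phase is invariant under the action of $\Gm$ with weights $1$ and $3$ on $y$ and $t$. For a complex that is equivariant under a linear action with positive weights, the stalk at the origin is the global cohomology \cite{Springer,Braden}. So the stalk is $H^*(\af^1\times\Gm,\LL(y^3/t))$.

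The map $(v,s)\mapsto(y,t)=(vs,s^3)$ is a Galois \'etale cover of degree $3$. Our group is therefore the space of invariants of the cube roots of unity in
\[
H^*(\af^1,\LL(v^3))\otimes H^*(\Gm,\overline{\mathbb Q}_\ell).
\]
They act trivially on the second factor. Their invariants in the first are $H^*(\af^1,\LL(v))=0$.
\end{proof}

\subsection{A compactification}
Embed $V$ in $\PP^h$, with hyperplane at infinity $\lambda=0$. Let $T_z$ and $Y_z$ be the linear forms with $t_z=T_z/\lambda$ and $y_z=Y_z/\lambda$. For a closed point $p\in\PP^h$, put
\begin{align*}
Z(p)&=\{z\in Z^+:T_z(p)=0\},\\
Z_1(p)&=\{z\in Z:T_z(p)=0,\ Y_z(p)\ne0\},\\
Z_2(p)&=\{z\in Z:T_z(p)=Y_z(p)=0\}.
\end{align*}
Call $p$ \emph{exceptional} if $\#Z(p)+\#Z_2(p)>h$.

A point at infinity is represented by a non-zero polynomial of degree less than $h$. This polynomial vanishes on $Z(p)$, and to order at least two on $Z_2(p)$. Thus
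\begin{equation}\label{infty count}
2\,\#Z_2(p)\le\#Z(p)+\#Z_2(p)\le h-1\qquad\text{if }\lambda(p)=0.
\end{equation}
So all exceptional points lie in $V$. Two of them with the same sets $Z(p)$ and $Z_2(p)$ differ by a polynomial with more than $h$ zeros, and hence coincide. There are therefore only finitely many exceptional points.

Suppose that $p$ is not exceptional. We regard linear forms as functions near $p$ by dividing them by a fixed form that is non-zero at $p$. If $p\in V$ we divide by $\lambda$, so that $\lambda=1$. By Hermite interpolation, the functions
\begin{equation}\label{coords}
T_z\ \ (z\in Z(p)),\qquad Y_z\ \ (z\in Z_2(p)),\qquad\text{and also }\lambda\text{ if }p\notin V,
\end{equation}
form part of a system of affine coordinates centred at $p$. Near $p$, the set $U$ is defined by $\lambda\prod_{z\in Z(p)}T_z\ne0$, and
\begin{equation}\label{local phase}
\varphi=\frac1{\lambda^2}\Big(g+\sum_{z\in Z_1(p)\cup Z_2(p)}\frac{Y_z^3}{T_z}\Big),\qquad g\text{ regular at }p.
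\end{equation}

For $z\in Z$, consider the ideal sheaf
\[
\JJ_z=(T_z,\ Y_z^2,\ Y_z\lambda^2,\ \lambda^4)
\]
on $\PP^h$. It is the unit ideal at $p$ unless $p\notin V$ and $z\in Z_2(p)$. Let $X$ be the blow-up of $\PP^h$ along $\prod_{z\in Z}\JJ_z$. This is an integral projective variety that contains $V$, and on which every $\JJ_z$ becomes invertible. Its charts are obtained by choosing one generator of each $\JJ_z$ and adjoining the quotients of the other generators by it.

Let $D_z$ be the effective Cartier divisor on $X$ defined locally by $T_z$ divided by a generator of $\JJ_z\OO_X$. Put
\[
D=\bigcup_{z\in Z}D_z,\qquad X'=X\setminus D.
\]

\begin{lem}\label{clean}
For $j:U\to X$, the complex $Rj_*\LL$ vanishes at every closed point $\xi\in D$ whose image $p\in\PP^h$ is not exceptional.
\end{lem}

\begin{proof}
Suppose first that $Z_1(p)$ contains an element $z_0$. For each $z\in Z_1(p)$, replace the coordinate $T_z$ by $u_z=T_z/Y_z^3$. Then replace $u_{z_0}$ by $u=u_{z_0}/(1+gu_{z_0})$. We obtain \'etale coordinates at $p$, in which \eqref{local phase} reads
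\[
\varphi=\frac1{\lambda^2u}+\varphi_0,
\]
with $\varphi_0$ a function of the coordinates other than $u$. The non-trivial ideals $\JJ_z$, and the conditions defining $U$ other than $u\ne0$, also involve only those coordinates. Blowing up commutes with flat base change, so Lemma \ref{models}(1) applies with $\omega=\lambda^2$.

Now suppose that $Z_1(p)=\varnothing$. Then $\xi\in D_z$ for some $z\in Z_2(p)$. Write $T=T_z$ and $Y=Y_z$. In the affine coordinates extending \eqref{coords}, write
\[
g=g_0+Yg_1+Tg_2,
\]
where the $g_i$ are regular at $p$, $g_0$ involves neither $T$ nor $Y$, and $g_1$ does not involve $T$. Since $\xi\in D_z$, the function $T$ does not generate $\JJ_z\OO_{X,\xi}$. If $Y\lambda^2$ generates it, then $Y/\lambda^2$ is a unit, and $\lambda^4$ generates it as well. So there are two cases.

\emph{Case 1: $\lambda^4$ is a generator.} This includes the case $p\in V$. Put $y=Y/\lambda^2$ and $t=T/\lambda^4$. The other non-trivial ideals involve neither $T$ nor $Y$. Hence a neighbourhood of $\xi$ is open in a product $\af^2_{y,t}\times W$, and in it $U$ is given by $\af^1\times\Gm\times W^\circ$. We have $t(\xi)=0$ and
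\[
\varphi=\frac{y^3}t+\varphi_0+(yg_1+\lambda^2tg_2),
\]
with $\varphi_0$ a function on $W^\circ$. The bracket is regular at $\xi$, so it only twists $Rj_*\LL$ by a lisse sheaf. Lemma \ref{models}(2) applies.

\emph{Case 2: $Y^2$ is a generator.} Put $t=T/Y^2$ and $\omega=\lambda^2/Y$. A neighbourhood of $\xi$ is open in a product $\af^1_t\times W$, where $Y$, $\lambda$ and $\omega$ are regular on $W$. In it $U$ is given by $\Gm\times W^\circ$, and $Y$ and $\omega$ are invertible on $W^\circ$ because $Y\omega=\lambda^2$. We have $t(\xi)=0$ and
\[
\varphi=\frac1\omega\Big(\frac1t+Ytg_2\Big)+\varphi_0=\frac1{\omega u}+\varphi_0,\qquad u=\frac t{1+Yt^2g_2},
\]
with $\varphi_0$ a function on $W^\circ$. Replacing $t$ by $u$ is \'etale at $\xi$, so Lemma \ref{models}(1) applies.
\end{proof}

\subsection{An affine model}
The hypothesis on $\#Z$ enters the proof of Proposition \ref{van prop} only through the next lemma.

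\begin{lem}\label{affine}
If $\#Z\ge2h-1$, there are an affine variety $\Sigma$ containing $U$ as a dense open subset, and a morphism $\Phi:X'\to\Sigma$ which is the identity on $U$ and satisfies $\Phi^{-1}(U)=U$.
\end{lem}

\begin{proof}
Let $f=\prod_{z\in Z}t_z$, so that $X'\cap V=\{f\ne0\}$. The map
\[
\Phi:X'\cap V\to\af^1\times\af^h,\qquad S\mapsto\Big(\frac1{f(S)},\frac S{f(S)}\Big)
\]
is a closed immersion into $\Gm\times\af^h$. Let $\Sigma$ be the closure of its image in $\af^1\times\af^h$.

Let $\xi\in X'$ lie over a point $p$ at infinity. As $\xi\notin D$, the function $T_z$ generates $\JJ_z\OO_{X,\xi}$ for every $z\in Z$. This forces $Z_1(p)=\varnothing$, and shows that $\lambda^4/T_z$ is regular at $\xi$. Near $\xi$ we therefore have
\[
\frac1f=(\text{unit})\cdot\lambda^{\#Z-4\#Z_2(p)}\prod_{z\in Z_2(p)}\frac{\lambda^4}{T_z}.
\]
By \eqref{infty count}, the exponent of $\lambda$ is at least $(2h-1)-2(h-1)=1$. The coefficients of $\lambda S$ are regular at $p$. Thus $\Phi$ is regular at $\xi$, and its first coordinate vanishes there, so that $\Phi(\xi)\notin U$.
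\end{proof}

\subsection{Proof of Proposition \ref{van prop}}
Let $i\ge h+2$. We show that the restriction map
\begin{equation}\label{restr}
H^i_c(U,\LL)=H^i(X,j_!\LL)\longrightarrow H^i(X',j_!\LL)
\end{equation}
is both injective and zero.

Let $\iota:D\to X$ and $j':X'\to X$ be the inclusions. The cone of
\[
j_!\LL\to Rj'_*(j_!\LL|_{X'})
\]
is $\iota_*R\iota^!j_!\LL[1]$. Up to a shift, $R\iota^!j_!\LL$ is the Verdier dual of $\iota^*Rj_*\LL$. By Lemma \ref{clean}, the cone is therefore supported on a finite subset of $D$. Its stalks there are those of $Rj'_*(j_!\LL|_{X'})$. They lie in degrees at most $h$ by Artin's theorem, because $j'$ is affine. Hence \eqref{restr} is injective.

Let $\overline\Sigma$ be the projective closure of $\Sigma$, and let $\widetilde X\subset X\times\overline\Sigma$ be the closure of the graph of $\Phi$. The two projections from $\widetilde X$ are proper, and are isomorphisms over $U$. So pullback identifies the groups $H^i(X,j_!\LL)$, $H^i(\widetilde X,j_!\LL)$ and $H^i(\overline\Sigma,j_!\LL)$. Under these identifications, \eqref{restr} is the pullback along $X'\to\Sigma\subset\overline\Sigma$. It factors through $H^i(\Sigma,j_!\LL)$, which vanishes by Artin's theorem. \qed

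\section{Bounding the Betti numbers}\label{sec:betti}

We follow the method of Wan and Zhang \cite{WZ}, which bounds the middle cohomology by specialization and the higher cohomology by hyperplane sections. Here we specialize from characteristic zero, where the Artin--Schreier sheaf becomes a Kummer sheaf.

\begin{lem}\label{betti}
Let $t_1,\dots,t_s$ be non-zero polynomials of degree at most $1$ on $\af^d$ over $\feq$, and let $p_1,\dots,p_s$ be polynomials of degree at most $3$. Suppose that $s\ge d$, and put $U_0=\{t_1\cdots t_s\ne0\}$. Then for every $\Lambda>0$,
\[
\dim H^d_c\Big(U_0,\LL\Big(\sum_ip_i/t_i\Big)\Big)\le(4\Lambda+4)^d\exp(s/\Lambda).
\]
\end{lem}

\begin{proof}
We may assume $d\ge1$. Let $\OO$ be the ring of Witt vectors of $\feq$, and let $K$ be an algebraic closure of its field of fractions. Lift the $t_i$ and $p_i$ to polynomials over $\OO$ of degrees at most $1$ and $3$. The possible lifts are Zariski dense among all such tuples over $K$. By Bertini's theorem we may therefore assume that the hyperplane at infinity, the hyperplanes $t_i=0$ and the cubics $t_i+4p_i=0$ form a divisor with simple normal crossings in $\PP^d_K$.

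Let $\mathcal U\subset\af^d_\OO$ be defined by $\prod t_i(t_i+4p_i)\ne0$. The structure map $\varpi:\mathcal U\to\operatorname{Spec}\OO$ is smooth and affine, with special fibre $U_0$. The double cover $\theta^2-\theta=p_i/t_i$ has discriminant $(t_i+4p_i)/t_i$, so it is \'etale over $\mathcal U$. Let $\mathcal F$ be the tensor product of the rank one sheaves attached to these covers. On the special fibre it is $\LL(\sum p_i/t_i)$.

By Gabber's affine Lefschetz theorem \cite{PS} and duality, $R\varpi_!\mathcal F[d+1]$ lies in perverse degrees $\ge0$. In particular, the cohomology of $R\varpi_!\mathcal F$ with supports in the closed point vanishes in degrees at most $d$. Since $R^i\varpi_!\mathcal F=0$ for $i<d$, the sheaf $R^d\varpi_!\mathcal F$ has no non-zero section supported at that point. This gives the specialization inequality of \cite{WZ},
\[
\dim H^d_c(U_0,\mathcal F)\le\dim H^d_c(\mathcal U_K,\mathcal F).
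\]

Over $K$, the boundary has normal crossings and $\mathcal F$ has monodromy $-1$ around $t_1=0$. Hence $H^*_c(\mathcal U_K,\mathcal F)$ is the cohomology of $j_!\mathcal F$ on the affine space $\PP^d_K\setminus\{t_1=0\}$. By Artin's theorem it vanishes above degree $d$, and it vanishes below degree $d$ because $\mathcal U_K$ is smooth and affine. Its dimension in degree $d$ is thus $(-1)^d$ times the Euler characteristic of $\mathcal U_K$. This number is the top Chern number of the logarithmic cotangent bundle, that is, the coefficient of $X^d$ in
\[
(1-X)^{d-s}(1-3X)^{-s}.
\]
As $s\ge d$, this series has non-negative coefficients. Evaluating it at $X=1/(4\Lambda+4)$ bounds the coefficient by $X^{-d}(1-4X)^{-s}=(4\Lambda+4)^d(1+1/\Lambda)^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exp thm}]
Absorbing $\Theta_0$ into one of the numerators, write $\varphi=\sum_{z\in Z^+}p_z/t_z$ with $\deg p_z\le3$. We have $\#Z^+\ge h$, so Lemma \ref{betti} bounds $\dim H^h_c(U,\LL)$.

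For a general hyperplane $\Pi\subset V$, Deligne's weak Lefschetz theorem \cite[Corollary 3.4.1]{Katz} says that $H^{h-1}(U,\LL)\to H^{h-1}(U\cap\Pi,\LL)$ is injective. By duality,
\[
\dim H^{h+1}_c(U,\LL)\le\dim H^{h-1}_c(U\cap\Pi,\LL),
\]
and Lemma \ref{betti} applies on $\Pi$. So each of the two groups left by Proposition \ref{van prop} has dimension at most $(4\Lambda+4)^h\exp(\#Z^+/\Lambda)$. The eigenvalues of Frobenius on $H^i_c(U,\LL)$ have absolute value at most $q^{i/2}$ by \cite{Deligne}. The Grothendieck trace formula completes the proof.
\end{proof}

\section{The case of a single odd exponent}\label{sec:one}

It remains to prove Theorem \ref{main} when $\epsilon_1=1$ and $\epsilon_2=\dots=\epsilon_r=2$. Translating $F$, we take $\alpha_1=0$. We may assume $q>r^2$, since otherwise \eqref{main eq} is trivial.

Let $\Delta(F)$ be the product of the monic irreducibles whose square divides some $F+\alpha_j$ with $j\ge2$. There are at most $rn/2$ of them, each of degree at most $n/2$. We must sum $\mu(F)$ over the $F\in M_n$ with $\Delta(F)=1$. Put $d_0=\lfloor n/4\rfloor$, and replace this condition by the weight
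\[
\sum_{D\mid\Delta(F),\ \deg D\le d_0}\mu(D).
\]
For squarefree $D$ of degree $d$, the condition $D\mid\Delta(F)$ defines a union of at most $r^d$ residue classes modulo $D^2$.

The replacement affects only those $F$ with $\deg\Delta(F)>d_0$. For each of them, the weight has at most
\[
(2r)^{d_0}\Big(1+\frac1{2r}\Big)^{rn/2}\le(6r)^{n/4}
\]
terms. Such a $\Delta(F)$ has a divisor whose degree lies in $(d_0,n/2]$: take a prime factor of degree greater than $d_0$ if there is one, and otherwise multiply prime factors until the degree first exceeds $d_0$. So the number of such $F$ is at most
\[
\sum_{d>d_0}(rq)^dq^{n-2d}\le2q^n(r/q)^{n/4}.
\]
The replacement thus costs at most $2(3r)^{n/2}q^{3n/4}$.

Next we claim that for squarefree $D$ of degree at most $d_0$, and any residue $a$,
\begin{equation}\label{AP}
\Big|\sum_{F\in M_n,\ F\equiv a\ (D^2)}\mu(F)\Big|\le2\cdot8^{n/2}q^{n/2}.
\end{equation}
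The sum is zero unless $g=\gcd(a,D^2)$ is squarefree. In that case $F=gG$, where $G$ runs over an invertible class modulo $D^2/g$, and $\mu(F)=\mu(g)\mu(G)$. By orthogonality it suffices to bound the coefficient of $u^{n-\deg g}$ in $1/L(u,\chi)$, for Dirichlet characters $\chi$ modulo $D^2/g$.

If $\chi$ is not principal, then by Weil's theorem $1/L(u,\chi)$ is a product of at most $n/2$ factors $(1-\omega u)^{-1}$ with $|\omega|\le q^{1/2}$. The coefficient is then at most $2^{3n/2}q^{n/2}$. If $\chi$ is principal, then $1/L(u,\chi)$ is $1-qu$ times such a product with $|\omega|=1$, and the coefficient is at most $(1+q)2^{3n/2}$. This proves \eqref{AP}.

The number of pairs $(D,a)$ that occur is at most $\sum_{d\le d_0}(rq)^d\le2(rq)^{n/4}$. Altogether,
\[
|C(\alpha_1,\dots,\alpha_r;n)|\le6(8r)^{n/2}q^{3n/4}\le(48r)^{n/2}q^{3n/4},
\]
which implies \eqref{main eq}.

\section{Computing the residues}\label{sec:comp}

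We prove Proposition \ref{formula}. Since $G'=B^2$, the polynomial $G$ is squarefree exactly when $A$ and $B$ have no common root, and we assume this. Let $n$ now denote the degree of $G$, and let $G^{[k]}$ be its $k$-th Hasse derivative.

Fix a root $\rho_i$ of $G$. Let $s_k(i)$ be the $k$-th elementary symmetric function of the numbers $1/(\rho_i+\rho_j)$, $j\ne i$. Expanding $G(\rho_i+X)$ gives $s_k(i)=G^{[k+1]}(\rho_i)/G'(\rho_i)$. In characteristic 2, Newton's identity for the sum of cubes reads
\[
\sum_{j\ne i}\frac1{(\rho_i+\rho_j)^3}=s_1(i)^3+s_1(i)s_2(i)+s_3(i).
\]
Multiply by $\rho_i^3$ and sum over $i$. The left side becomes
\[
\sum_{i<j}\frac{\rho_i^3+\rho_j^3}{(\rho_i+\rho_j)^3}=\binom n2+\Berl G.
\]
Lagrange interpolation of $x^3$ shows that each set of four roots contributes $1$ to $\sum_i\rho_i^3s_3(i)$. Therefore
\begin{equation}\label{berl res}
\Berl G=\binom n2+\binom n4+\sum_i\res_{\rho_i}\Omega,\qquad
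\Omega=\frac{x^3G^{[2]}\big((G^{[2]})^2+G'G^{[3]}\big)}{G\,(G')^2}\,dx.
\end{equation}

By \eqref{decomp}, $G=a^4+xb^4+x^2c^4+x^3d^4$. So
\[
G'=b^4+x^2d^4,\qquad G^{[2]}=c^4+xd^4,\qquad G^{[3]}=d^4.
\]
It follows that $(G^{[2]})^2+G'G^{[3]}=Q^4$, and
\[
\Omega=\Big(\frac QB\Big)^4\,\frac{x^3G^{[2]}}G\,dx.
\]
As $n$ is odd, $\deg A\le\deg B$, and hence $\deg Q<\deg B$. Thus $\Omega/dx$ has degree at most $-3$, and $\Omega$ has no pole at infinity. By the residue theorem, the sum in \eqref{berl res} equals $\sum_{B(z)=0}\res_z\Omega$.

For any rational function $f$, the Laurent expansion at $z$ shows that $\res_z(f\,dx)=\big(\res_z\sqrt{f'}\,dx\big)^2$. This is the usual property of the Cartier operator, and we apply it twice. Using $G^{[2]}=(A')^2+x(B')^2$, $(xA)'=a^2$ and $(xB)'=b^2$, we compute
\begin{align*}
\big(x^3G^{[2]}G\big)'&=x^2(AA'+xBB')^2,\\
\big(x(AA'+xBB')G\big)'&=A^2a^2c^2+x^2B^2c^4+x^2A^2d^4+x^2B^2b^2d^2\\
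&=(AP+xBQ)^2.
\end{align*}
At a root $z$ of $B$ we have $A(z)\ne0$ and $(AP+xBQ)/G\equiv P/A$ modulo $B$ in the local ring. Hence
\[
\res_z\Omega=\Big(\res_z\frac QB\cdot\frac{AP+xBQ}G\,dx\Big)^4=\Big(\res_z\frac{PQ}{AB}\,dx\Big)^4.
\]
Together with \eqref{berl} and \eqref{berl res}, this proves \eqref{res formula}.

Finally, let $z$ be a simple root of $B$, and let $a,b,c,d$ stand for their values at $z$. Then $d\ne0$ and $b=z^{1/2}d$. Put $t=a+z^{1/2}c$ and $y=c+z^{1/4}d$, so that
\[
A(z)=t^2,\qquad B'(z)=d^2,\qquad Q(z)=y^2,\qquad P(z)=ct+z^{1/2}y^2.
\]
With $v=z^{1/4}y^2/(td)$, we obtain
\[
\res_z\frac{PQ}{AB}\,dx=\frac{cy^2}{td^2}+v^2=\frac{y^3}{td^2}+v+v^2.
\]
Summed over a Galois-stable set of $z$, both $v$ and $y^3/(td^2)$ give elements of $\fq$. Inside $\chi_2$ we may therefore drop $v+v^2$ and square what remains. Since $y^2=A'(z)+z^{1/2}B'(z)$, this gives \eqref{simple formula}. \qed

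\end{document}
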